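\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\kk}{\overline{k}}
\newcommand{\zz}{\overline{z}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\susp}{\Sigma\mkern-10.1mu/}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}

\title{Totally real cycles and the Almgren isomorphism theorem}
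\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the group of mod 2 cycles formed by the real loci of the $p$-dimensional subvarieties of a real projective variety $X$, with the topology of flat convergence in bounded degree. For every smooth $X$ we prove that this group is weakly homotopy equivalent to a union of components of the space of all flat mod 2 cycles on $X(\R)$. Its group of components is the algebraic homology of $X(\R)$, and its $n$-th homotopy group is $H_{p+n}(X(\R);\Z_2)$ for every $n\geq 1$. For singular varieties we show that the homotopy groups are finite, compute them from a resolution, and obtain a suspension theorem. The main step is a vanishing theorem for higher Chow groups taken modulo the subvarieties whose function field cannot be ordered.
\end{abstract}

\section{Introduction}

A variety over $\R$ can be viewed as a complex variety with an involution, or through its real points alone. Following Teh (see \cite{T2}), we use the words \emph{totally real} for the second point of view. Its basic results, beginning with the theorem of Nash and Tognoli, say that polynomials are nearly as flexible as smooth functions once a homological obstruction vanishes (see \cite{AK}, \cite{BCR}). The obstruction comes from the subgroup $H^{alg}_p(X(\R);\Z_2)$ spanned by the classes of subvarieties (see \cite{BH}), which can be smaller than the whole homology group. These results treat one cycle at a time. Our subject is the space of all cycles.

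The model is Lawson's theorem. Almgren showed that the $n$-th homotopy group of the space of all $p$-cycles on a compact manifold is its $(p+n)$-th homology group (see \cite{Al}). Lawson deduced from his suspension theorem that on complex projective space the algebraic cycles alone have these homotopy groups (see \cite{L}). How much of this survives on an arbitrary smooth projective variety is the central problem of Lawson homology. Friedlander and Mazur conjectured that the homotopy groups vanish in high degrees, and Suslin conjectured that they agree with singular homology as soon as $n$ reaches the codimension of the cycles (see \cite{FM}, \cite{FW}). Both conjectures are open, and the second implies Grothendieck's standard conjectures (see \cite{Be}).

Two real versions of the theory are close to this paper. The first uses the reduced cycle group $R_p(X)$, the group of real cycles modulo those of the form $c+\overline c$. Lam computed its homotopy type for projective spaces (see \cite{La}), and Teh developed a homology theory from it (see \cite{T1}). Heller and Voineagu used the Milnor conjecture to prove the analogue of the Friedlander--Mazur conjecture for this theory (see \cite{HV1}). They also disproved Teh's conjecture on its image in the homology of $X(\R)$, so the cycle map is not surjective in general (see \cite{HV2}). Note that $R_p(X)$ still contains subvarieties with no real points. The second version is the group $RZ_p$ of \cite{T2}, generated by the subvarieties whose real points are Zariski dense, and topologized by complexification. It is not closed under limits, and the suspension theorem of \cite{T2} is proved for two enlargements of it. The principle put forward there is that complex theorems should have totally real counterparts with $\Z_2$-coefficients.

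In this paper we prove the counterpart of Lawson's theorem for all smooth projective varieties. We reduce $RZ_p$ modulo 2, and we let cycles of bounded degree converge when their real loci converge. The resulting topological group $\cA_p(X)$ is contained in the group $\cZ_p(X(\R))$ of flat mod 2 cycles. We show that for smooth $X$ the inclusion is a weak homotopy equivalence onto the components that it meets (Theorem \ref{main}). Thus
$$\pi_0\cA_p(X)=H^{alg}_p(X(\R);\Z_2),\qquad \pi_n\cA_p(X)=H_{p+n}(X(\R);\Z_2)\quad\mbox{for all } n\geq 1.$$
So the analogue of Suslin's conjecture holds, and it holds from $n=1$ on, in every codimension. In geometric terms, a family of cycles in an algebraic homology class, parametrized by a finite complex, can be deformed to a family of algebraic cycles of bounded degree. The new family is unique up to deformation through such families. For singular $X$ we prove that the homotopy groups are finite, we compute them from a resolution, and we prove the suspension theorem with no enlargement.

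The proof has two parts. In Sections 3 to 5 we identify $\pi_*\cA_p(X)$, for any projective $X$, with the homology of a complex whose $m$-chains are cut out of $m$-dimensional subvarieties by $m-p$ inequalities. Complexes of this kind were introduced by Pennaneac'h, who computed their homology for affine and projective spaces (see \cite{P}). The new point is Theorem \ref{vanishing}, on the totally real higher Chow groups of a field. We derive it from the exact sequence of Orlov, Vishik and Voevodsky (see \cite{OVV}) and Levine's coniveau tower (see \cite{Le}), adapting the method of semilocal simplices of Suslin and Voevodsky (see \cite{SV2}). In Sections 6 and 7 we compute the homology of this complex for smooth $X$, using bordism of manifolds with corners. The lowest degree of this computation is the theorem of Ischebeck and Sch\"ulting (see \cite{IS}). The corresponding computation for Nash constructible chains is due to McCrory and Parusi\'nski (see \cite{MP}). Our arguments depend on $\Z_2$-coefficients and on real approximation, and they do not bear on the complex conjectures.

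\section{Totally real cycles}

A variety is a reduced quasi-projective scheme over $\R$. For real algebraic sets, regular maps and the real spectrum $\Sper$ we refer to \cite{BCR}. From now on, homology has coefficients in $\Z_2=\Z/2$.

Let $C_m(X)$ be the group of semialgebraic $m$-chains of $X(\R)$. Its elements are the semialgebraic subsets of dimension at most $m$, taken modulo subsets of smaller dimension and added by symmetric difference. The complex $C_*(X)$ computes the Borel--Moore homology of $X(\R)$ (see \cite{MP}).

\begin{definition}
For an algebraic $p$-cycle $c=\sum n_iV_i$ on $X$, let $[c]=\sum n_i[V_i(\R)]\in C_p(X)$. This chain is a cycle. We denote the group of all such cycles by $\cA_p(X)$.
\end{definition}

For an integral variety $V$, the chain $[V]$ is nonzero exactly when $V(\R)$ is Zariski dense, that is, when the field $\R(V)$ is real (can be ordered). The $p$-dimensional subvarieties with this property form a basis of $\cA_p(X)$. So $\cA_p(X)$ is the reduction modulo 2 of the group of totally real cycles of \cite{T2}.

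\begin{definition}
Suppose that $X\subset\PP^N$ is projective. Let $\mathscr C_{p,\leq d}(X)$ be the Chow variety of effective $p$-cycles of degree at most $d$. Let $\cA_{p,d}(X)$ be the set of all $[c]$ with $c\in\mathscr C_{p,\leq d}(X)(\R)$, with the flat topology of mod 2 chains in $\PP^N(\R)$ (see \cite{Fl}). We give $\cA_p(X)=\bigcup_d\cA_{p,d}(X)$ the direct limit topology.
\end{definition}

\begin{proposition}\label{topology}
The map $\mathscr C_{p,\leq d}(X)(\R)\to\cA_{p,d}(X)$ is continuous. The spaces $\cA_{p,d}(X)$ can be realized as compact semialgebraic sets so that these maps, the inclusions and the addition are semialgebraic.
\end{proposition}

\begin{proof}
Let $c_\nu\to c$. By Crofton's formula the cycles $[c_\nu]$ have bounded mass. By the compactness theorem of \cite{Fl}, it suffices to show that any flat limit $S$ of a subsequence is $[c]$. The cycle $S$ is supported in the real points of the support $|c|$. Let $x$ be a real point at which $|c|$ is smooth, and let $e$ be the multiplicity of $c$ there. Take a conjugation invariant coordinate polydisc $D\times D'$ around $x$ in which $|c|=D\times 0$. For large $\nu$, the cycle $c_\nu$ restricts to a branched cover of $D$ of degree $e$, close to $D\times 0$. The nonreal points of a real fiber come in pairs, so $[c_\nu]$ projects to $e[D(\R)]$. Therefore $S=[c]$ near $x$. Hence $S+[c]$ is supported in a set of dimension less than $p$, and it is zero.

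We have $[c]=[c']$ exactly when $c+c'=2c_1+c_2$ with $c_1,c_2$ real and effective and $\dim|c_2|(\R)<p$. So this equivalence relation is semialgebraic, and by continuity it is closed. The quotient of a compact semialgebraic set by such a relation is semialgebraic (see \cite{Br}).
\end{proof}

Thus $\cA_p(X)$ is a topological abelian group with the homotopy type of a CW complex, and it is a topological quotient of the group of real cycles.

\begin{definition}
For a field $F\supset\R$, let $k_j(F)=K^M_j(F)/2$ and $\rho=\{-1\}\in k_1(F)$. The sign of a symbol $\{a_1,\dots,a_j\}$ is the characteristic function of the set of orderings at which all the $a_i$ are negative. We denote the image and the kernel of the sign map $k_j(F)\to C(\Sper F,\Z_2)$ by $\kk_j(F)$ and $k^0_j(F)$. These groups are zero for $j<0$.
\end{definition}

The degree zero part of $k_*(F)[\rho^{-1}]$ is a Boolean algebra generated by the elements $\{a\}/\rho$, and its homomorphisms to $\Z_2$ are the orderings of $F$. By Stone duality it is $C(\Sper F,\Z_2)$. Therefore $k^0_*(F)$ consists of the elements killed by a power of $\rho$. Multiplication by $\rho$ commutes with residues and norms, so $k^0_*$, $\kk_*$ and $k_*[\rho^{-1}]$ are cycle modules in the sense of Rost \cite{R}. The cycle complex of the last one is $C_*(X)$, with the boundary given by residues and the push-forward given by norms (see \cite{Sc1}, \cite{P}).

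\begin{definition}
Let $G_*(X,p)\subset C_*(X)$ be the subcomplex
$$G_m(X,p)=\bigoplus_{\dim V=m}\kk_{m-p}(\R(V)),$$
where $V$ runs over the integral closed subvarieties of $X$. It is spanned by the chains $V(\R)\cap\{a_1<0,\dots,a_{m-p}<0\}$. Its lowest term is $G_p(X,p)=\cA_p(X)$.
\end{definition}

If a rational map is regular along the support of a compact chain of $G_*(-,p)$, then the push-forward of the chain again lies in $G_*(-,p)$.

We will use the following properties of a cycle module $M_*$ (see \cite{R}, \cite{Dg}). Its unramified elements form homotopy invariant Nisnevich sheaves with transfers $M_j$ on smooth varieties. Their cohomology, with or without supports, is computed by the cycle complex. The higher cohomology vanishes on semilocalizations of smooth varieties. In particular, for $X$ smooth of dimension $p+q$,
\begin{equation}\label{gersten}
H_{p+n}(G_*(X,p))=H^{q-n}(X,\kk_q).
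\end{equation}

\begin{definition}
For $T$ smooth, let $z_X(T)$ be the group of cycles on $T\times X$ which are equidimensional of relative dimension $p$ over $T$. It is a presheaf with transfers (see \cite{FV}). Let $F_X(T)$ be its quotient by the subgroup of all $Z$ with $[Z]=0$.
\end{definition}

\begin{lemma}\label{fibers}
For $Z\in z_X(T)$, we have $[Z]=0$ if and only if $[Z_t]=0$ for all $t\in T(\R)$. The groups $F_X(T)$ form a presheaf with transfers.
\end{lemma}

\begin{proof}
Take a dense open $T^\circ\subset T$ such that, for each component $V$ of $Z$, the smooth locus of $V\to T$ is dense in every fiber over $T^\circ$. If $[V]=0$, then $V$ has no smooth real point, so $[V_t]=0$ for $t\in T^\circ(\R)$. If $[Z]\neq 0$, some component of odd multiplicity has a real point over $T^\circ$ at which it is smooth over $T$ and meets no other component. The fiber through this point has $[Z_t]\neq0$. This proves the equivalence with $T^\circ$, or any dense open subset of it, in place of $T$.

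Now let $[Z]=0$ and $t\in T(\R)$. Pull back to a smooth curve which passes through $t$ and meets $T^\circ$, and shrink the curve so that $t$ is the divisor of a function $u$. By what we have shown, the new cycle $Z'$ has $[Z']=0$. The chain $[Z_t]$ is the boundary of $\{u\}\cdot[Z']$, so it is zero.

The fiber at a real point of a transfer of $Z$ is a sum of cycles $Z_t$ with $t$ real and of cycles of the form $c+\overline c$. Hence transfers preserve the condition.
\end{proof}

Let $\Delta^n=\{t_0+\dots+t_n=1\}\subset\A^{n+1}$ be the algebraic simplex, and let $\delta^n\subset\Delta^n(\R)$ be the usual compact simplex.

\begin{definition}
The sweeping map $\Phi:F_X(\Delta^n)\to G_{p+n}(X,p)$ sends $Z$ to the push-forward to $X$ of the part of $[Z]$ which lies over $\delta^n$.
\end{definition}

The image lies in $G_{p+n}(X,p)$ because the characteristic function of $\delta^n$ is the sign of $\{-t_1/t_0,\dots,-t_n/t_0\}$. Taking residues along the faces shows that $\Phi$ is a chain map.

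\section{Algebraic simplices}

In this section we show that the homotopy groups of $\cA_p(X)$ can be computed with algebraic simplices. The method is that of Suslin--Voevodsky \cite{SV1} and Friedlander--Walker \cite{FW}, carried out with semialgebraic sets.

\begin{definition}
Let $H$ be a presheaf of $\Z_2$-vector spaces on compact semialgebraic sets and continuous semialgebraic maps. We write $|H|$ for the complex $H(\delta^\bullet)$. We call $H$ locally zero if each section over each $P$ vanishes on some finite jointly surjective family $P_a\to P$.
\end{definition}

\begin{lemma}\label{recognition}
If $H$ is locally zero, then $|H|$ is acyclic.
\end{lemma}

\begin{proof}
For a family $P_a\to P$ as above, let $Q$ be the cokernel of the map of free presheaves $\bigoplus\Z_2[P_a]\to\Z_2[P]$. It is locally zero, and the augmented \v Cech complex of the family is a resolution of it. The complex $|\Z_2[P]|$ computes the homology of $P$. So $|Q|$ is acyclic, by cohomological descent for proper surjections (see \cite[5.3.5]{De}).

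Any locally zero $H$ is a quotient of a direct sum of such presheaves $Q$, and the kernel $H'$ is locally zero. Thus $H_n(|H|)\cong H_{n-1}(|H'|)$, and the result follows by induction on $n$.
\end{proof}

\begin{theorem}\label{simplices}
Suppose that $X$ is projective. Restricting families from $\Delta^n$ to $\delta^n$ gives isomorphisms
$$H_n(F_X(\Delta^\bullet))\cong\pi_n\cA_p(X).$$
\end{theorem}

\begin{proof}
For any quasi-projective $\R$-scheme $T$, let $F(T)$ be the group of maps $T(\R)\to\cA_p(X)$ induced by morphisms from $T$ to the Chow varieties. If $T$ is smooth, these morphisms are the effective elements of $z_X(T)$ (see \cite{F}). So in this case $F(T)=F_X(T)$, by Lemma \ref{fibers}.

For a presheaf $H$ on such schemes put
$$H^{sa}(P)=\varinjlim_{P\to T(\R)}H(T),$$
the limit being over continuous semialgebraic maps. It is filtered, so $H\mapsto H^{sa}$ is exact. Let $F_n(T)=F(T\times\Delta^n)$, and consider the double complex $B_{m,n}=F_n^{sa}(\delta^m)$.

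\emph{Step 1. The complex $B_{\bullet,0}$ computes $\pi_*\cA_p(X)$.}
Let $S(P)$ be the group of continuous semialgebraic maps from $P$ to the sets $\cA_{p,d}(X)$. The complex $|S|$ computes $\pi_*\cA_p(X)$, since semialgebraic and ordinary homotopy groups agree (see \cite{DK}). The cokernel of $F^{sa}\to S$ is locally zero, as we see by pulling back the surjection $\mathscr C_{p,\leq d}(X)(\R)\to\cA_{p,d}(X)$.

An element of the kernel is given by $f\in F(T)$ vanishing on the image of $P\to T(\R)$. By the finiteness theorem (see \cite[2.7.2]{BCR}), this image is a finite union of sets $\{g_1\geq0,\dots,g_l\geq0\}$ in affine open subsets of $T$. The preimage in $P$ of such a set lifts to the real points of the scheme $\{y_i^2=g_i\}$, and on this scheme $f$ is zero. So the kernel is locally zero as well, and Lemma \ref{recognition} applies.

\emph{Step 2. The map $B_{\bullet,0}\to\Tot B$ is a quasi-isomorphism.}
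For any $H$ there is a natural map $H(-\times\A^1)^{sa}(P)\to H^{sa}(P\times[0,1])$. Triangulating the prisms $\delta^m\times[0,1]$, we see that the evaluations at $0$ and $1$ are homotopic maps $|H(-\times\A^1)^{sa}|\to|H^{sa}|$. Apply this to $H=F_n$ and a linear contraction of $\Delta^n$. It shows that $B_{\bullet,0}\to B_{\bullet,n}$ is a homotopy equivalence for each $n$.

\emph{Step 3. The map $F_X(\Delta^\bullet)=B_{0,\bullet}\to\Tot B$ is a quasi-isomorphism.}
Let $H$ be one of the homology presheaves of $F_\bullet$. By Lemma \ref{recognition} and the spectral sequence of $B$, it suffices to show that the map from the constant presheaf $H(\Spec\R)$ to $H^{sa}$ has locally zero kernel and cokernel. It is injective on every nonempty $P$.

On smooth varieties, $H$ is a homotopy invariant presheaf with transfers which is killed by 2. The rigidity theorem says that a section of such a presheaf becomes constant on a pointed \'etale neighborhood of any given rational point (see \cite[Theorem 4.4]{SV1}, and \cite{AD} for ground fields which are not algebraically closed). Take $h\in H(T)$ and $P\to T(\R)$. By resolution of singularities and induction on dimension, there is a projective morphism $T'\to T$, surjective on real points, with $T'$ smooth. The compact set $P\times_{T(\R)}T'(\R)$ surjects onto $P$. It is covered by finitely many compact semialgebraic sets, each of which lifts to an \'etale neighborhood where $h$ is constant. So the cokernel is locally zero.

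Finally, $B$ maps to the double complex $B'$ of all continuous maps $\delta^m\times\delta^n\to\cA_p(X)$. Both edges of $B'$ are quasi-isomorphic to $\Tot B'$. By Steps 1 and 2, $\Tot B\to\Tot B'$ is a quasi-isomorphism. By Step 3, so is $B_{0,\bullet}\to B'_{0,\bullet}$.
\end{proof}

\section{Semilocal simplices}

In this section $F$ is a finitely generated field over $\R$. Let $\hD^n$ be the semilocalization of $\Delta^n_F$ at its vertices. Let $Q_m$ be the projective quadric $x_0^2+\dots+x_m^2=0$, for $m\geq1$. We use three known results.

\begin{enumerate}
\item[(A)] The group $k^0_j(F)$ is generated by the norms from the residue fields of the closed points of the quadrics $(Q_m)_F$. This is \cite[Theorem 2.1]{OVV}, applied to the powers of $\rho$.

\item[(B)] Let $E$ be a presheaf of spectra on smooth varieties which is homotopy invariant and satisfies Nisnevich excision. Let $E^{(i)}(Y)$ be the total spectrum of
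$$n\longmapsto\varinjlim_W E^W(Y\times\Delta^n),$$
where $E^W$ is the spectrum with supports in $W$, and $W$ runs over the closed subsets meeting every face in codimension at least $i$. Then $E^{(0)}(Y)\simeq E(Y)$. The cofiber of $E^{(i+1)}(Y)\to E^{(i)}(Y)$ is the total spectrum of a simplicial spectrum whose terms are sums of the total spectra of $(\Omega^i_{\PP^1}E)(\hD^\bullet)$, for various fields $F$. This is the description of the layers in \cite{Le}.

\item[(C)] The complex $k_j(\hD^\bullet)$ is acyclic for $j\geq2$. Indeed, for $i\geq1$ the motivic complex $\Z(i)$ has zero total cohomology on $\hD^\bullet$ (see \cite{S2}, \cite{KL}). By the Milnor conjecture and its Beilinson--Lichtenbaum form (see \cite{V}, \cite{SV2}), $k_j[-j]$ is the cone of a map $\Z/2(j-1)\to\Z/2(j)$.
\end{enumerate}

Let $\Pi^n$ be the semilocalization of $\Delta_F^n\times\A^1$ at the points $(v,0)$ and $(v,1)$, where $v$ runs over the vertices. Let $s$ be the coordinate on $\A^1$. The simplices of the standard triangulation of a prism give maps $\hD^{n+1}\to\Pi^n$. So for any presheaf $H$, the restrictions $H(\Pi^\bullet)\to H(\hD^\bullet)$ to $s=0$ and to $s=1$ are chain homotopic.

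\begin{definition}
For $j\geq1$, let $L_j$ be the presheaf with transfers
$$L_j=\bigoplus_{m\geq1}\Z_{tr}(Q_m\times\Gm^{j-1}\times\Gm)\big/\Z_{tr}(Q_m\times\Gm^{j-1}\times 1).$$
The function field of $Q_m$ is not real. So the symbol $\{u_1,\dots,u_j\}$ formed by the coordinates of $\Gm^j$ defines a morphism $L_j\to k_j^0$.
\end{definition}

\begin{lemma}\label{quadrics}
The map $L_j\to k^0_j$ is surjective on every semilocalization of a smooth variety. The complex $L_j(\hD^\bullet)$ is acyclic.
\end{lemma}

\begin{proof}
The cokernel is a homotopy invariant presheaf with transfers, and by (A) it vanishes on fields. The sections of such a presheaf over a smooth semilocal scheme inject into its sections at the generic points (see \cite[Theorem 11.1]{MVW}). This proves the first assertion.

For the second we use Suslin's rational contraction (see \cite{S2}). Pull back a finite correspondence from $\hD^n$ to $\Pi^n$. The closed points of its support lie over $s=0$ or $s=1$, so $(1-s)u_j+s$ is a unit on the support. Replacing $u_j$ by this unit defines a chain map $L_j(\hD^\bullet)\to L_j(\Pi^\bullet)$. It restricts to the identity at $s=0$ and to zero at $s=1$.
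\end{proof}

\begin{proposition}\label{acyclic}
The complex $\kk_j(\hD^\bullet)$ is acyclic for every $j\geq1$.
\end{proposition}

\begin{proof}
Every homology class of a simplicial abelian group has a representative whose faces are all zero. For $j=1$, such a representative is the sign of a unit $u$ which is a sum of squares in the function field of each face. The unit $(1-s)^2u+s^2$ on $\Pi^n$ has the same property. So its sign is a cycle of $\kk_1(\Pi^\bullet)$. It restricts to the sign of $u$ at $s=0$ and to zero at $s=1$, which settles this case.

Let $j\geq2$. The sequence $0\to k^0_j\to k_j\to\kk_j\to0$ is exact on each $\hD^n$. By (C), it suffices to show that $k^0_j(\hD^\bullet)$ is acyclic. Let $\phi\in k_j^0(\hD^n)$ have all its faces zero. By (C) there is $\psi\in k_j(\hD^{n+1})$ whose zeroth face is $\phi$ and whose other faces are zero.

Let $A$ be the ring of $\hD^{n+1}$, and let $t=t_0\cdots t_{n+1}$. Zariski locally $\psi$ is an \'etale cohomology class. So its sign extends to a locally constant function on $\Sper A$, compatible with pull-back (see \cite{Sc2}). Let $K$ be the closed set where this function is 1. The faces of $\psi$ have zero sign, so $t$ does not vanish on $K$.

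Each point of $K$ specializes to a closed point of $K$, and the residue field of a closed point is archimedean over $A$. So each point of $K$ lies in an open set $\{b^2t^2>1\}$ with $b\in A$. By compactness there is a sum of squares $a\in A$ with $at^2>1$ on $K$. Put
$$A'=A[y]/(y^2-1+at^2).$$
Since $t$ vanishes at the vertices, $A'$ is finite and \'etale over $A$, and hence smooth and semilocal. The image of $\Sper A'$ misses $K$. Therefore the pull-back of $\psi$ lies in $k^0_j(A')$. By Lemma \ref{quadrics} it lifts to an element $\lambda\in L_j(A')$.

Setting $y=1$ lifts all the faces of $\hD^{n+1}$ to $\Spec A'$, compatibly on their intersections. Let $\lambda_i\in L_j(\hD^n)$ be the restriction of $\lambda$ to the $i$-th face. Then $\sum(-1)^i\lambda_i$ is a cycle of $L_j(\hD^\bullet)$ which maps to $\phi$. By Lemma \ref{quadrics} it is a boundary, and so is $\phi$.
\end{proof}

\begin{definition}
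Let $Y$ be a smooth variety or the spectrum of $F$. Let $\zz^q(Y,\bullet)$ be the quotient of Bloch's cycle complex $z^q(Y,\bullet)$ by the even cycles and the subvarieties whose function field is not real.
\end{definition}

To see that this is a complex, let $W$ be a closed subset of codimension at least $q$ in a smooth variety. The group $H^q_W(K^M_q)$ is the group of cycles of codimension $q$ supported in $W$, and $H^q_W(\kk_q)$ is its quotient by the cycles named in the definition. Hence the pull-back of cycles along a morphism of smooth varieties passes to these quotients, provided that the preimage of $W$ has codimension at least $q$. Our complex is a cycle complex with coefficients in the birational sheaf $\kk_0$, in the sense of \cite{KL}. The sweeping map is defined on it by the same formula as before.

\begin{theorem}\label{vanishing}
We have $H_n(\zz^q(F,\bullet))=0$ for $n\neq q$, and the sweeping map is an isomorphism $H_q(\zz^q(F,\bullet))\to\kk_q(F)$.
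\end{theorem}

\begin{proof}
Apply (B) to the Eilenberg--Mac Lane spectra $E(Y)$ of $R\Gamma(Y,\kk_q)$. Then $\Omega^i_{\PP^1}E$ corresponds to $\kk_{q-i}[-i]$. By Proposition \ref{acyclic}, the layers with $i<q$ are contractible. Hence $E^{(q)}(Y)\simeq E(Y)$.

The cohomology of $\kk_q$ with supports of codimension at least $q$ is concentrated in degree $q$, because $\kk_j=0$ for $j<0$. So $E^{(q)}(Y)$ is a shift of $\zz^q(Y,\bullet)$, and
$$H_n(\zz^q(Y,\bullet))\cong H^{q-n}(Y,\kk_q).$$
Passing to the generic point of a model $Y$ of $F$ proves the first assertion.

There are no cycles of codimension $q$ in $\Delta_F^{q-1}$, so $CH^q(F,q)\to H_q(\zz^q(F,\bullet))$ is onto. The Nesterenko--Suslin isomorphism $CH^q(F,q)\cong K^M_q(F)$ sends a closed point to the norm of $\{-t_1/t_0,\dots,-t_q/t_0\}$, up to sign (see \cite{NS}). So $\Phi$ is onto. By (A), its kernel is generated by the push-forwards of closed points of $\Delta^q_{F'}$, where $F'/F$ is finite and $F'$ is not real. An extension of odd degree of a real field is real. So such a push-forward is either even or supported at a point whose residue field is not real. In both cases it is zero in $\zz^q(F,q)$.
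\end{proof}

\section{The sweeping map}

We use Suslin's generic equidimensionality theorem \cite[Theorem 1.1]{S1}. Let $U$ be affine, let $V\subset U\times\A^n$ be closed of dimension at most $n+p$, and let $D\subset\A^n$ be an effective divisor. The theorem says that any $U$-morphism $U\times D\to U\times\A^n$ extends to a $U$-endomorphism of $U\times\A^n$ under which the preimage of $V$ has fibers of dimension at most $p$ over $\A^n\setminus D$. The next proof is Suslin's, and we recall it to show that it applies to our quotients.

\begin{lemma}\label{moving}
Suppose that $U$ is smooth and affine of dimension $p+q$. The inclusion $F_U(\Delta^\bullet)\subset\zz^q(U,\bullet)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $Z\in\zz^q(U,N)$ be an element whose boundary is equidimensional. Let $W_N$ be its support, and let $W_n$ be the union of the preimages of $W_{n+1}$ under the face maps. By Suslin's theorem and induction on $n\leq N$, there are $U$-morphisms
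$$h_n:U\times\Delta^n\times\A^1\to U\times\Delta^n$$
which commute with the faces and are the identity at $s=0$, such that $h_n^{-1}(W_n)$ has fibers of dimension at most $p$ over $\Delta^n\times(\A^1\setminus0)$.

Let $B$ be the affine span of a simplex in the triangulation of the prism. The projection of $B$ to $\Delta^n$ is a face of dimension at most $\dim B$. Treating $s=0$ and $s\neq0$ separately, we see that the part of $h_n^{-1}(W_n)$ over $B$ has dimension at most $p+\dim B$. So pulling back along $h_n$ and the simplices of the prism defines a chain homotopy on the cycles supported in the sets $W_n$. It passes to $\zz^q$, as all such pull-backs do. It preserves equidimensional cycles, and it connects the identity to a map with equidimensional values. Thus $Z$ is a boundary modulo $F_U(\Delta^\bullet)$.
\end{proof}

\begin{theorem}\label{sweeping}
For every variety $X$, the map $\Phi:F_X(\Delta^\bullet)\to G_{p+\bullet}(X,p)$ is a quasi-isomorphism. If $X$ is projective, then
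$$\pi_n\cA_p(X)\cong H_{p+n}(G_*(X,p))\quad\mbox{for all } n\geq0.$$
\end{theorem}

\begin{proof}
Let $Y\subset X$ be closed, with complement $U$. The sequence
$$0\to G_*(Y,p)\to G_*(X,p)\to G_*(U,p)\to0$$
is exact. So is $0\to F_Y\to F_X\to F_U$, as one sees from the bases of these groups. The cokernel of $F_X\to F_U$ is a quotient of the cokernel of $z_X\to z_U$, whose cdh sheaf is zero. A presheaf with transfers with zero cdh sheaf is acyclic on $\Delta^\bullet$. For both facts see \cite[Theorems 5.5 and 5.11]{FV}.

Let $D(X)$ be the cone of $\Phi$. We obtain an exact triangle $D(Y)\to D(X)\to D(U)$. By noetherian induction we may assume that $D(X)\simeq D(U)$ for every nonempty open $U\subset X$. Pass to the limit over the smooth affine neighborhoods of one generic point, with residue field $F$. If they have dimension less than $p$, both complexes are zero. Otherwise, by Lemma \ref{moving}, the limit is the cone of the sweeping map from $\zz^q(F,\bullet)$ to the group $\kk_q(F)$ placed in degree $q$. It is acyclic by Theorem \ref{vanishing}. The last assertion now follows from Theorem \ref{simplices}.
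\end{proof}

\begin{corollary}\label{suspension}
Let $X\subset\PP^N$ be any projective variety, and let $\susp X\subset\PP^{N+1}$ be the cone over it. The suspension map $\cA_p(X)\to\cA_{p+1}(\susp X)$ is a homotopy equivalence for all $p\geq0$.
\end{corollary}

\begin{proof}
Suspension is continuous on Chow varieties, hence on their quotients. The vertex does not contribute to $G_*(\susp X,p+1)$, and its complement is a line bundle over $X$. Under $\Phi$, suspension becomes the pull-back of cycle complexes to this bundle. This is a quasi-isomorphism by \cite[Proposition 8.6]{R}.
\end{proof}

\section{Corners}

To compute the homology of $G_*(X,p)$ we need many chains which are defined by few inequalities.

\begin{definition}
Let $t_1,\dots,t_r$ be smooth functions on a manifold. A corner set of depth at most $l$ is a compact open subset $W$ of $\{t_1\geq0,\dots,t_r\geq0\}$ such that, at each point of $W$, at most $l$ of the $t_i$ vanish and those which vanish have independent differentials. For $J\subset\{1,\dots,r\}$, let $W_J$ be the subset of $W$ where $t_i=0$ for all $i\in J$.
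\end{definition}

The use of elementary symmetric functions in the next lemma comes from the description of simple polytopes by few polynomials (see \cite{AH}). We also use the following standard fact. A smooth function which vanishes on a nonsingular algebraic subset $\Gamma$ is a combination, with smooth coefficients, of generators of the ideal of $\Gamma$. So on compact sets it is a $C^\infty$ limit of polynomials which vanish on $\Gamma$.

\begin{lemma}\label{inequalities}
Let $V\subset\R^N$ be a real algebraic set of dimension $p+j$, and let $t_1,\dots,t_r$ be regular functions on it. Let $W$ be a corner set of depth at most $j$ in the nonsingular locus of $V$. Suppose that $\Gamma=\bigcup_{|J|=j}W_J$ is empty or is a nonsingular algebraic set. Then all the chains $[W_J]$ lie in $G_*(V,p)$.
\end{lemma}

\begin{proof}
Each $W_J$ satisfies the same hypotheses in its own Zariski closure, with $j-|J|$ in place of $j$. So it suffices to treat $W$. If $j=0$, then $W=\Gamma$ is algebraic. Let $j\geq1$. Adding constant functions 1, we may assume that $r\geq j$. Write
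$$\prod_{i=1}^r(u+t_i)=\sum_{i=0}^ra_iu^i,\qquad S=\{x\in V: a_0\geq0,\dots,a_{j-2}\geq0\},\qquad a=a_{j-1}.$$
All the $t_i$ are nonnegative exactly when all the $a_i$ are, since a monic polynomial with nonnegative coefficients has no positive root. On $W$ we have $a_i>0$ for $i\geq j$, and $a$ vanishes exactly on $\Gamma$. Hence $W$ has a neighborhood $U$ in $V$ such that $U\cap S\cap\{a\geq0\}=W$.

Let $d$ be the distance to $\Gamma$, with $d=1$ if $\Gamma$ is empty. We claim that $|a|\geq\epsilon d$ on $S$ near $\Gamma$, for some $\epsilon>0$. Work near a point of $\Gamma$, and let $t'$ be the tuple of the $j$ functions which vanish there. Then $|t'|$ is comparable to $d$. Let $c>0$ be the product of the other functions. If $j=1$, then $a=ct'$. If $j\geq2$, let $e_1,e_2$ be the first two elementary symmetric functions of $t'$. Then $a=ce_1+O(|t'|^2)$ and $a_{j-2}=ce_2+O(|t'|^3)$. On $S$ this gives
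$$a^2\geq a^2-2ca_{j-2}=c^2|t'|^2+O(|t'|^3),$$
which proves the claim.

Extend $a$ smoothly to $\R^N$. Let $\chi:\R^N\to[0,1]$ be a smooth function which is 1 near $W$ and 0 on $V\setminus U$, and put $h_0=\chi a+\chi-1$. Then $h_0>0$ on $W\setminus\Gamma$ and $h_0<0$ on $S\setminus W$. Choose $R$ with $W\subset\{|x|<R\}$. For a smaller $\epsilon$ we have $|h_0|\geq\epsilon d$ on $S\cap\{|x|\leq3R\}$. So a polynomial $h_1$ which vanishes on $\Gamma$, and is $C^1$-close to $h_0$ on the ball $|x|\leq3R$, has the same signs as $h_0$ on this part of $S$.

Let $\omega$ be a sum of squares of polynomials with zero set $\Gamma$, and put
$$h=h_1-\omega\cdot(|x|/2R)^{2\nu}.$$
The function $h_1/\omega$ has polynomial growth on $|x|\geq3R$. Thus for large $\nu$ we have $h<0$ on all of $S\setminus W$, while still $h>0$ on $W\setminus\Gamma$. The set
$$\{x\in V: a_0>0,\dots,a_{j-2}>0,\ h>0\}$$
is defined by $j$ inequalities. It is contained in $W$, and it contains the points of $W$ where no $t_i$ vanishes. So it represents $[W]$.
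\end{proof}

The next lemma is a relative form of Nash's theorem (compare \cite{AK}).

\begin{lemma}\label{nash}
Let $f$ be a smooth map from an $e$-dimensional manifold $M$ to a nonsingular real algebraic set $Y$, and let $W\subset M$ be compact. Let $\Gamma\subset W$ be a closed submanifold of $M$ with trivial normal bundle. Suppose that $\Gamma$ is identified with a nonsingular real algebraic set, possibly empty, on which $f$ is regular. Then a neighborhood of $W$ can be identified with an open subset of the nonsingular locus of an $e$-dimensional real algebraic set $V$, in such a way that $\Gamma$ is a nonsingular algebraic subset of $V$ and there is a regular map $g:V\to Y$ which equals $f$ on $\Gamma$ and is as $C^1$-close to $f$ near $W$ as we wish.
\end{lemma}

\begin{proof}
The bundle $TM|_\Gamma$ is algebraic. So there is a classifying map $\tau$ for $TM$, with values in a large Grassmannian $Gr$, which is regular on $\Gamma$. Over $Y\times Gr$, form the sum of the tautological bundle and an algebraic bundle whose sum with $T(Y\times Gr)$ is trivial. Let $Y'$ be the product of its total space with $\R^N$. Choose an embedding $\kappa:M\to\R^N$ which extends an algebraic embedding of $\Gamma$, and embed $M$ in $Y'$ by $(f,\tau,0,\kappa)$. Then $\Gamma$ is a nonsingular algebraic subset of $Y'$.

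The bundle $TY'|_M$ is the sum of $TM$ and a trivial bundle. So the normal bundle of $M$ is trivial once $N$ is large enough. Near $W$, the manifold $M$ is therefore the zero set of a submersion to some $\R^c$. Approximate this submersion by a polynomial map which vanishes on $\Gamma$. Near $W$, its zero set is a small section of the normal bundle, equal to zero on $\Gamma$. Let $V$ be the Zariski closure of this section, and let $g$ be the projection to $Y$.
\end{proof}

For the rest of this section, $X$ is a connected smooth projective variety, and $E_1,\dots,E_r$ are smooth divisors on it with normal crossings. Put $E_J=\bigcap_{i\in J}E_i$ and $E_\emptyset=X$. Let $s_i$ be the section of $\mathcal O(E_i)$ which defines $E_i$.

\begin{definition}
Let $\cY$ be the variety of all triples $(x,t,w)$ with $x\in X$, $t\in\A^r$ and $w$ in the fiber of $\bigoplus\mathcal O(E_i)$ at $x$, such that
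$$s_i(x)=t_iw_i\quad\mbox{for all } i.$$
Fix $l\geq0$. Let $P\subset\cY(\R)$ be the set where all the $t_i$ are nonnegative and at most $l$ of them vanish. Let $P_J\subset P$ be the set where $t_i=0$ for $i\in J$, and let $B=\coprod_{|J|=l}P_J$.
\end{definition}

Since the $E_i$ have normal crossings, the morphism $t:\cY\to\A^r$ is smooth. So $P$ is a manifold with corners, and its boundary $\partial P$ is the union of the faces $P_{\{i\}}$. For $|J|\leq l$, the interior of $P_J$ is the product of an open orthant with a vector bundle over $E_J(\R)$. Hence the projection $P_J\to E_J(\R)$ is a homotopy equivalence.

A smooth map $f$ from an $e$-dimensional manifold to $\cY(\R)$ will be called neat if $W=f^{-1}\{t_1\geq0,\dots,t_r\geq0\}$ is a corner set of depth at most $l$ for the functions $t_i\circ f$. It then defines a class in $H_e(P,\partial P)$. Under Poincar\'e duality, restriction of compactly supported cohomology from $P$ to $B$ is a map $H_e(P,\partial P)\to H_{e-l}(B)$. It takes the class of $f$ to the class of $f^{-1}(B)\to B$. We call a homology or bordism class of $B$ algebraic if it is represented by a regular map from a compact nonsingular real algebraic set.

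\begin{lemma}\label{bordism}
Every class $\xi\in H_e(P,\partial P)$ is represented by a neat map $f$. If the restriction $\gamma$ of $\xi$ to $B$ is algebraic, then $f$ can be chosen so that $f^{-1}(B)$ is a nonsingular real algebraic set on which $f$ is regular.
\end{lemma}

\begin{proof}
By Thom's theorem \cite{Th}, the unoriented cobordism spectrum is a sum of Eilenberg--Mac Lane spectra. So the map from cobordism to cohomology has a natural section $\theta$. Let $x_\omega$ be a homogeneous basis of the cobordism ring, with $x_0=1$. Every cobordism class is uniquely a sum $\sum x_\omega\theta(\gamma_\omega)$, and the $\gamma_\omega$ depend on it naturally. We use these facts with compact supports.

We first show, by induction on dimension, that $\theta(\gamma)$ is algebraic whenever $\gamma\in H_*(B)$ is. Represent $\gamma$ by a regular map $g:\Gamma\to B$, and write the bordism class of $g$ as $\theta(\gamma)+\sum_{\omega\neq0}x_\omega\theta(\gamma_\omega)$. By naturality, $\gamma_\omega$ is the push-forward of a polynomial in the Stiefel--Whitney classes of $g^*TB-T\Gamma$. These bundles are algebraic, so this polynomial is dual to an algebraic cycle on $\Gamma$ (see \cite{BH}, \cite{BCR}). Resolving the cycle, we see that $\gamma_\omega$ is algebraic. It has smaller dimension than $\gamma$, so $\theta(\gamma_\omega)$ is algebraic. The $x_\omega$ are algebraic by the Nash--Tognoli theorem. Hence $\theta(\gamma)$ is algebraic.

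Now represent $\theta(\xi)$ by a compactly supported map from $P\times\R^N$ to a Thom space. Extend it to a neighborhood of $P$, and make it transverse to the zero section on every face. The preimage of the zero section is a neat map which represents $\xi$.

The restriction of $\theta(\xi)$ to $B$ is $\theta(\gamma)$. If $\gamma$ is algebraic, we first enlarge $N$ and use homotopy extension to make the map on $B\times\R^N$ equal to the Pontryagin--Thom map of a regular representative of $\theta(\gamma)$. This map is already transverse, so it need not be changed afterwards.
\end{proof}

\begin{definition}
Let $\cK_l$ be the complex whose elements of degree $e$ are the families $z=(z_J)$ with $z_J\in C_{e-|J|}(E_J)$ and $z_J=0$ for $|J|>l$. Its differential is
$$(Dz)_J=\partial z_J+\sum_{i\notin J}z_{J\cup\{i\}}.$$
\end{definition}

\begin{proposition}\label{corners}
Let $z$ be a cycle of $\cK_l$ of degree $p+j$, where $l\leq j$. If $l=j$, suppose that $z_J\in\cA_p(E_J)$ for $|J|=l$. Then $z$ is homologous in $\cK_l$ to a cycle $w$ such that $w_J\in G_*(E_J,p)$ for all $J$, including $J=\emptyset$.
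\end{proposition}

\begin{proof}
Replacing each $E_J(\R)$ by $P_J$ does not change the homology of $\cK_l$. So the Mayer--Vietoris resolution for the faces of $\partial P$ gives $H_*(\cK_l)\cong H_*(P,\partial P)$. Under this isomorphism, the class of a neat map corresponds to the family of the images of its faces $W_J$ in the spaces $E_J(\R)$.

Let $\xi$ correspond to $z$. Every class comes from a neat map, so the restriction $\gamma$ of $\xi$ to $B$ corresponds to the classes of the cycles $z_J$ with $|J|=l$. For such $J$ the projection $P_J\to E_J(\R)$ has a regular section, given by $t_i=w_i=0$ for $i\in J$ and $t_i=1$, $w_i=s_i$ for $i\notin J$. Thus if $l=j$, resolving the cycles $z_J$ shows that $\gamma$ is algebraic.

Represent $\xi$ by a neat map $f$ as in Lemma \ref{bordism}. Put $\Gamma=f^{-1}(B)$ if $l=j$, and $\Gamma=\emptyset$ if $l<j$. The functions $t_i\circ f$ trivialize the normal bundle of $\Gamma$. Lemma \ref{nash} gives a regular map $g:V\to\cY(\R)$ close to $f$. Transversality is an open condition, so the restriction of $g$ to a neighborhood of the old corner set is neat and represents $\xi$. Let $W\subset V$ be its corner set.

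If $l=j$, the set $\bigcup_{|J|=j}W_J$ is a small deformation of $\Gamma$ which contains $\Gamma$, so it equals $\Gamma$. If $l<j$, it is empty. By Lemma \ref{inequalities}, the chains $[W_J]$ lie in $G_*(V,p)$. Their push-forwards to $X$ form the required cycle $w$.
\end{proof}

\section{The Almgren isomorphism}

\begin{proposition}\label{chains}
Suppose that $X$ is smooth and projective. The map $H_m(G_*(X,p))\to H_m(X(\R))$ is injective for all $m$, and surjective for $m>p$.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected. Surjectivity is the case $r=l=0$ of Proposition \ref{corners}.

We prove injectivity by induction on $\dim X$. Let $\zeta\in G_m(X,p)$ be a cycle which bounds in $C_*(X)$. If $m\geq\dim X$, then $\zeta=0$. Otherwise $\zeta$ is supported in a proper closed subvariety. By a sequence of blow-ups with smooth centers, we turn the preimage of this subvariety into a union $E$ of smooth divisors $E_1,\dots,E_r$ with normal crossings. By (\ref{gersten}) and the blow-up formula for motives (see \cite[Corollary 15.13]{MVW}), pull-back to the new variety is injective on $H_m(G_*(X,p))$. It commutes with the map of sheaves induced by $\kk_*\subset k_*[\rho^{-1}]$, and the pull-back of the class of $\zeta$ vanishes outside $E$. So we may assume that $E\subset X$, that $\zeta\in G_m(E,p)$, and that $\zeta=\partial c$ with $c\in C_{m+1}(X)$.

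The sequence
$$\cdots\to\bigoplus_{|J|=2}G_*(E_J,p)\to\bigoplus_{|J|=1}G_*(E_J,p)\to G_*(E,p)\to0$$
is exact, since the summand belonging to each subvariety is the augmented chain complex of a simplex. Hence there is a cycle $z$ of $\cK_j$, where $j=m+1-p$, such that $z_\emptyset=c$ and
\begin{equation}\label{condition}
z_J\in G_*(E_J,p)\ \mbox{ for } J\neq\emptyset,\qquad z_\emptyset+c\in G_{m+1}(X,p).
\end{equation}

Suppose that $z$ is a cycle of $\cK_l$ satisfying (\ref{condition}), with $1\leq l\leq j$. Proposition \ref{corners} applies to it and gives a cycle $w$. For $|J|=l$, the cycle $z_J+w_J$ lies in $G_*(E_J,p)$ and bounds in $C_*(E_J)$. Since $\dim E_J<\dim X$, it equals $\partial b_J$ for some $b_J\in G_*(E_J,p)$. Put $b_J=0$ for $|J|\neq l$. Then $z+w+Db$ is a cycle of $\cK_{l-1}$ which again satisfies (\ref{condition}).

After $j$ such steps we reach $l=0$, where $\partial z_\emptyset=0$. Then $\zeta$ is the boundary of the chain $z_\emptyset+c\in G_{m+1}(X,p)$.
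\end{proof}

\begin{remark}
It is essential to use $\kk_*$ in place of $k_*$. Already the map $H^0(X,k_q)\to H^0(X(\R))$ can fail to be surjective for $q=1,2,3$ (see \cite{BL}).
\end{remark}

We can now prove the main result.

\begin{theorem}\label{main}
Suppose that $X$ is a smooth projective variety over $\R$ and $p\geq0$. The sweeping map gives isomorphisms
$$\pi_0\cA_p(X)\cong H^{alg}_p(X(\R);\Z_2),\qquad\pi_n\cA_p(X)\cong H_{p+n}(X(\R);\Z_2)\quad(n\geq1).$$
The inclusion of $\cA_p(X)$ in the space $\cZ_p(X(\R))$ of flat mod 2 cycles is a weak homotopy equivalence onto the union of the components whose homology class is algebraic.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem \ref{sweeping} and Proposition \ref{chains}. For the second, we check that $\Phi$ agrees with Almgren's isomorphism $\pi_n\cZ_p(X(\R))\cong H_{p+n}(X(\R))$ (see \cite{Al}, and \cite{GL} for mod 2 coefficients). This is clear for $n=0$.

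For $n\geq1$, that isomorphism is computed as follows. Given a map $(\delta^n,\partial\delta^n)\to(\cZ_p(X(\R)),0)$, take a fine subdivision of $\delta^n$. Extend the values at the vertices to a chain map of degree $p$ which is zero on $\partial\delta^n$ and has small mass on all cells of positive dimension. Then add its values on the cells of dimension $n$.

Let our map come from an element $Z\in F_X(\Delta^n)$ whose faces are all zero. To a simplex $\tau$ of an iterated barycentric subdivision we assign the chain $\Phi(\tau^*Z)$. This is a chain map, and its values on the $n$-simplices add up to $\Phi(Z)$. It remains to bound the masses.

If $\dim\tau=i\geq1$, the chain is supported in the union $S_\tau\subset X(\R)$ of the real fibers of $|Z|$ over $\tau$. The sets $S_\tau$ belong to one semialgebraic family and have dimension at most $p+i$. So almost every linear subspace of codimension $p+i$ meets $S_\tau$ in a number of points bounded independently of $\tau$. If a sequence of simplices $\tau$ shrinks to a point, the sets $S_\tau$ accumulate only on one fiber. This fiber has dimension at most $p$, so almost every such subspace misses it. By Crofton's formula and dominated convergence, the masses tend to zero. Since $\delta^n$ is compact, they tend to zero uniformly with the mesh.
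\end{proof}

\begin{definition}
For $Y$ smooth and projective, let $T_*(Y,p)\subset C_*(Y)$ be the subcomplex formed by all chains of dimension greater than $p$ and by the $p$-cycles whose homology class is algebraic.
\end{definition}

\begin{corollary}\label{singular}
Let $X$ be any projective variety. The groups $\pi_n\cA_p(X)$ are finite, and they vanish for $p+n>\dim X$. If $X_\bullet\to X$ is a cubical hyperresolution by smooth projective varieties, then
$$\pi_n\cA_p(X)\cong H_{p+n}(\Tot T_*(X_\bullet,p)).$$
\end{corollary}

\begin{proof}
We use Theorem \ref{sweeping}, which gives the vanishing at once. By the localization sequence, $G_*(-,p)$ takes abstract blow-up squares to homotopy push-outs. So $G_*(X,p)$ is quasi-isomorphic to $\Tot G_*(X_\bullet,p)$. By Proposition \ref{chains}, the natural inclusion $G_*(Y,p)\subset T_*(Y,p)$ is a quasi-isomorphism for every smooth projective $Y$. The homology of $T_*(Y,p)$ is finite.
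\end{proof}

The complex $T_*(Y,p)$ lies between the canonical truncations of $C_*(Y)$ in degrees $p+1$ and $p$. So for singular $X$, the classes swept out by families of algebraic $p$-cycles form a subgroup lying between two consecutive steps of the real weight filtration of \cite{MP}.

\begin{example}
For every smooth projective $X$ there is a homotopy equivalence
$$\cA_p(X)\simeq H_p^{alg}(X(\R);\Z_2)\times\prod_{n\geq1}K(H_{p+n}(X(\R);\Z_2),n).$$
On the other hand, if $X$ is the union of four real planes in general position in $\PP^3$, then $\pi_1\cA_1(X)\to H_2(X(\R);\Z_2)$ is not surjective. So smoothness is needed in Theorem \ref{main}.
\end{example}

\begin{proof}
A topological abelian group with the homotopy type of a CW complex is a product of Eilenberg--Mac Lane spaces, so the first assertion follows from Theorem \ref{main}.

For the second, note that $H_2(X(\R))$ is the group of cycles in $C_2(X)$. Consider the boundary of a tetrahedron cut out by the four planes. Its part in each plane is a triangle. The boundary of a chain of $G_2(\PP^2,1)$ is an algebraic cycle, and the boundary of a triangle is not. So this class does not come from $G_*(X,1)$.
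\end{proof}

\end{document}
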